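# Simple modules of finite Gelfand–Kirillov dimension over Lie algebras of vector fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be the Lie algebra of vector fields on a smooth affine variety $X$ of dimension $n$. We classify all simple $V$-modules of finite Gelfand–Kirillov dimension, assuming neither a grading nor an action of functions. They correspond bijectively to certain differentiable $AV$-modules on the symmetric powers of $X$. Those of the least positive dimension, $n$, come from twisted holonomic $\mathcal D$-modules. We also classify the nonzero primitive ideals of $U(V)$, and we prove that holonomic $AV$-modules are differentiable.

## 1. Introduction

Throughout, $\Bbbk$ is an uncountable algebraically closed field of characteristic zero, and $X$ is a smooth irreducible affine variety of dimension $n\ge1$. Put $A=\Bbbk[X]$, $V=\operatorname{Der}A$ and $U=U(V)$. An *$AV$-module* is a module over $A\#U$. It is *holonomic* if it is finitely generated of GK dimension $n$. A *chart* is a principal open set with étale coordinates. Every finite subset of $X$ lies in a chart.

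### Previous results

The known classifications of simple $V$-modules concern special varieties and special classes of modules. Weight modules with finite multiplicities were classified on tori by Mathieu [Ma] and Billig–Futorny [BF]. On $\mathbb A^n$ they were classified by Grantcharov–Serganova [GS], after Xue–Lü [XL] settled the bounded case. Smooth modules on $\mathbb A^n$ are classified in [Li].

For general $X$, the theory has assumed a compatible action of $A$. Bouaziz–Rocha [BoR] proved that $AV$-modules finite over $A$ are differentiable. Billig–Rocha proved the same for holonomic $AV$-modules on $\mathbb A^n$ [BR1]. In [BR2] they described the simple holonomic $AV$-modules on any $X$, assuming differentiability. That this assumption is automatic was conjectured in [BB, §8] and [BR2, §3].

For the Witt algebras, Pham constructed primitive ideals of $U$ by the orbit method and conjectured that the construction is exhaustive [Ph1, Conjecture 8.6]. The primitive ideals of the one-point quotients of $U(\operatorname{Der}\Bbbk[t])$ were determined in [Ph2]. Using work of Feigin–Kanel-Belov–Khoroshkin [FKK], Petukhov [Pe] proved the case $A=\Bbbk[t^{\pm1}]$ of Proposition 4.1 below.

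### New results

For $r\ge0$ let $S=A^{(r)}=(A^{\otimes r})^{\mathfrak S_r}$ be the coordinate ring of the symmetric power $X^{(r)}$. Let $J\subset S\otimes A$ be the ideal of the incidence variety $\{(\xi,y):y\in\xi\}$. An *$A^{(r)}V$-module* is a module over $S\#U$. It is *differentiable* if, for some $N$, it is a module over
$$\mathcal E_{r,N}=(S\#U)/\big(J^N(S\otimes V)\big).$$
For $r=1$ this is the usual notion. The algebras $\mathcal E_{r,N}$ are Noetherian (§3).

Let $X^r_\circ\subset X^r$ be the space of $r$ distinct points. Let $\mathfrak l=\mathfrak l_N$ be the finite-dimensional Lie algebra of vector fields on $\mathbb A^n$ vanishing at $0$, modulo those vanishing to order $N$. A differentiable module $T$ pulls back to a sheaf $\mathcal T$ on $X^r_\circ$, which is locally a module over $\mathcal D\otimes U(\mathfrak l)^{\otimes r}$ (§3).

Call $T$ **admissible** if it is simple and differentiable, $\mathcal T\ne0$, and none of the $r$ copies of $\mathfrak l$ kills a nonzero local section of $\mathcal T$. For $r=0$ this means $T=\Bbbk$. For $r=1$ it means that $T$ is a simple differentiable $AV$-module which is not a $\mathcal D$-module.

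**Theorem A.** *Every admissible $A^{(r)}V$-module $T$ has a unique simple $V$-submodule $L(T)$. For a simple $V$-module $M$ the following are equivalent:*

1. *$\operatorname{GKdim}M<\infty$;*
2. *$\operatorname{Ann}_UM\neq0$;*
3. *$M\cong L(T)$ for some $r\ge0$ and some admissible $T$.*

*The module $M$ determines $r$ and the isomorphism class of $T$. Moreover, $\operatorname{GKdim}_UM=\operatorname{GKdim}_{S\#U}T$, and this is an integer $\ge rn$.*

For a rational $GL_n$-module $W_0$, let $\mathcal J^{W_0}$ be the corresponding module of tensor fields, so that $\Lambda^k\Bbbk^n$ gives $\Omega^k$. Let $\Bbbk_\lambda$ be the character $\lambda\operatorname{tr}$ of $\mathfrak{gl}_n$. Let $\mathcal D^\lambda$ be the ring of differential operators twisted by $(\Omega^n)^\lambda$. Its modules are the $AV$-modules in which $(f\eta)m=f(\eta m)+\lambda\eta(f)m$.

**Theorem B.** *Every $V$-module with nonzero action has GK dimension at least $n$. The simple $V$-modules of GK dimension $n$ are exactly:*

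* *$P\otimes_A\mathcal J^{W_0}$, where $P$ is a simple holonomic $\mathcal D^\lambda$-module, $W_0$ is simple, and $W_0\otimes\Bbbk_\lambda\not\cong\Lambda^k\Bbbk^n$ for $0\le k\le n$;*
* *$d(P\otimes_A\Omega^{k-1})\subset P\otimes_A\Omega^k$, where $P$ is a simple holonomic $\mathcal D$-module and $1\le k\le n$.*

**Theorem C.** *Every finitely generated $AV$-module of GK dimension less than $2n$ is differentiable. The bound $2n$ is sharp.*

Thus the differentiability conjecture holds for sheaves of $AV$-modules on every smooth quasi-projective variety. Remark 5.2 extends it to continuous actions of the completed sheaf $\widehat{\mathcal{AV}}$. We make no claim about discontinuous actions of the completion.

For $p\in X$ and an $\mathfrak l$-module $W$, let $R_p(W)=\delta_p\otimes W$ be the Rudakov $AV$-module, where $\delta_p$ is the $\mathcal D$-module of delta functions. Let $\Pi$ be the union over $N$ of the sets of primitive ideals of $U(\mathfrak l_N)$, with the augmentation ideal removed.

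**Theorem D.** *The nonzero primitive ideals of $U$ correspond bijectively to the finite multisets of elements of $\Pi$. The multiset $\{\operatorname{Ann}W_1,\dots,\operatorname{Ann}W_r\}$, with the $W_i$ simple, corresponds to the annihilator of $\bigotimes_iL(R_{p_i}(W_i))$, for any distinct points $p_i\in X$.*

In particular, the parameter set depends only on $n$. For $n=1$ the algebra $\mathfrak l$ is solvable, so $\Pi$ is given by the orbit method, as Pham's conjecture predicts.

The main step is to derive identities from growth alone. A dimension count produces identities valid in a finite range of degrees (§4), and Proposition 2.2 extends them to all degrees.

## 2. Tensors vanishing on diagonals

Fix generators $t_1,\dots,t_\nu$ of $A$ and a finite-dimensional space $E\subset V$ with $AE=V$. Let $A_D$ be the span of the monomials of degree at most $D$, and put $V_D=A_DE$. For $a,b,t\in A$ and $\eta\in V$,
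$$[a\eta,bt\eta]-[at\eta,b\eta]=2ab\,\eta(t)\eta.\tag{1}$$
The fields $\eta(t_j)\eta$ with $\eta\in E$ span every tangent space, so they generate $V$ over $A$. Hence there is an integer $c$ such that every element of $V_D$ is a sum of fields $f\eta(t_j)\eta$ with $f\in A_{D+c}$.

By (1), $V_D\subset[V_{D-1},V_{c+3}]$ for $D\ge2$. So $V$ is perfect and is generated by $F=V_{c+3}$ (on finite generation see also [Bo]). Putting $U_l=(\Bbbk+F)^l$, we have $V_l\subset U_l$ for $l\ge1$.

The space $V^{\otimes r}$ is a module over $R=A^{\otimes r}$ and over $V$. Multiplication $\mu:V^{\otimes r}\to U$ is equivariant for the adjoint action. We write $\omega m$ for $\mu(\omega)m$.

Let $G_{ij}\subset R$ be the span of the functions $t_a(x_i)-t_a(x_j)$, and let $\Delta_{ij}=RG_{ij}$. Put $G_r=\prod_{i<j}G_{ij}$, $\mathfrak d_r=RG_r$, and
$$B_r(N,D)=G_r^N\,V_D^{\otimes r},\qquad B_r(N)=\mathfrak d_r^N\,V^{\otimes r}.$$
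Thus $B_0(N)=\Bbbk$ and $B_1(N)=V$. We use two facts constantly.

**(P1)** The bracket is a bidifferential operator of total order one, so it kills $\Delta_{12}^2V^{\otimes2}$. Hence interchanging the factors $i,i+1$ of $\omega\in\Delta_{i,i+1}^2V^{\otimes r}$ does not change $\mu(\omega)$.

**(P2)** By the Leibniz rule, $F\cdot B_r(N,D)\subset B_r(N,D+c_1)$, with $c_1$ independent of $N$ and $D$. Hence $B_r(N,D+c_1l)m=0$ implies $B_r(N,D)U_lm=0$. In particular, the vectors killed by $B_r(N)$ form a submodule.

The **width** of a $V$-module is the least $r$ such that some $B_{r+1}(N)$ kills it. A module of finite width has nonzero annihilator, since $\mu$ is injective on symmetric tensors.

**Lemma 2.1.** *For each $r$ there is $C$ such that, for $N\ge2$ and $D\ge CN$,*
$$\mu B_r(4N,3D/2)\subset\mu B_r(N,D)\cdot\mu B_r(N,D).$$
*In particular, modules of width less than $r$ are closed under extensions.*

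*Proof.* Every element of $B_r(4N,3D/2)$ is a sum of tensors
$$\omega=g\bigotimes_i a_ib_i\,\eta_i(s_i)\eta_i,$$
with $\eta_i\in E$, $s_i\in\{t_1,\dots,t_\nu\}$ and $a_i,b_i\in A_{3D/4+c+1}$. Here $g$ is a product of $4N$ elements of $G_{ij}$ for each $i<j$.

Replace each position $i$ by two positions $i,i'$. Lift $g$ to $\tilde g$ by assigning $N$ of its factors to each of the pairs $ij$, $ij'$, $i'j$, $i'j'$. Put
$$\tilde\omega=\tilde g\bigotimes_i\tfrac12\big(a_i\eta_i\otimes b_is_i\eta_i-a_is_i\eta_i\otimes b_i\eta_i\big).$$
By (1), bracketing every pair $i,i'$ sends $\tilde\omega$ to $\omega$.

Expand these $r$ commutators in $U$. By (P1), factors from different pairs may be interchanged. In each term, move the first factor of every pair to the left. The result lies in $B_r(N,D')\otimes B_r(N,D')$ with $D'=3D/4+c+2+rN$. For $C$ large, $D'\le D$. ∎

**Proposition 2.2.** *For each $r\ge1$ there is $C_r$ with the following property. Suppose that no nonzero vector of a $V$-module $M$ is killed by any $B_{r-1}(N')$. If $m\in M$, $N\ge2$, $D\ge C_rN$ and $B_r(N,D)m=0$, then $B_r(N)m=0$.*

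*Proof.* For $r=1$ this holds because $F$ generates $V$. Let $r\ge2$ and use induction. It suffices to prove $B_r(N,2D)m=0$, since this step can be iterated.

Put $L=4r(1+c_1r)$, choose $h$ with $(3/2)^h\ge L$, and put $N'=4^hN$. Take $C_r\ge4^h\max(C,C_{r-1},\nu r)$. Applying Lemma 2.1 $h$ times gives $B_r(N',LD)m=0$. By (P2),
$$B_r(N',4rD)\,U_{4r(r-1)D}\,m=0.\tag{2}$$

We claim that $B_{r-1}(N',D)\otimes B_r(N,2D)$ kills $m$. Call the positions $x_1,\dots,x_{r-1},y_1,\dots,y_r$. This space is spanned by tensors $g(x)g'(y)\phi(x,y)e$, where $g\in G_{r-1}^{N'}$, $g'\in G_r^N$, $e\in E^{\otimes(2r-1)}$, and $\phi$ is a polynomial of total degree at most $3rD$. The polynomial
$$p_{aj}=\prod_{i=1}^{r-1}\big(t_a(y_j)-t_a(x_i)\big)^{N'}$$
is homogeneous and monic in $t_a(y_j)$. Division gives $\phi=\phi_0+\sum p_{aj}\phi_{aj}$. Here $\deg\phi_{aj}\le3rD$, and $\phi_0$ has degree at most $\nu rN'\le D$ in each $y_j$.

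The term containing $\phi_0$ lies in $V^{\otimes(r-1)}\otimes B_r(N,D)$, so it kills $m$. In the term containing $p_{aj}$, the factor $g'$ and (P1) let us move $y_j$ ahead of the other $y$'s. Since $gp_{aj}\in G_r^{N'}$, the result lies in $B_r(N',4rD)\otimes V_{4rD}^{\otimes(r-1)}$. It kills $m$ by (2). This proves the claim.

So for $\omega\in B_r(N,2D)$, the vector $\omega m$ is killed by $B_{r-1}(N',D)$. The hypothesis on $M$ implies the same hypothesis for $r-1$. By induction $B_{r-1}(N')$ kills $\omega m$, and therefore $\omega m=0$. ∎

## 3. Differentiable modules

Fix $r\ge1$, and write $\mathfrak d=\mathfrak d_r$ and $\mathfrak e=S\cap\mathfrak d$. The ideals $J,\mathfrak d,\mathfrak e$ are $V$-stable. The map $X^r_\circ\to X^{(r)}$ is an $\mathfrak S_r$-torsor over the complement of the zero set of $\mathfrak e$. The Lie algebra $V$ spans every tangent space of $X^r_\circ$.

Let $S_l$ be the filtration of $S$ by degree in fixed generators. The GK dimension of $(S\#U)m$ is the growth exponent of $S_lU_lm$.

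The incidence variety is finite over $X^{(r)}$. So finitely many $v_j\in V$ span $(S\otimes V)/J^N(S\otimes V)$ over $S$. Give the generators of $S$ weight $1$ and the $v_j$ a large weight. The associated graded algebra of $\mathcal E=\mathcal E_{r,N}$ is then commutative and finitely generated. Hence $\mathcal E$ is Noetherian, and its finitely generated modules have finite integral GK dimension.

**Lemma 3.1.** *Let $T$ be an $\mathcal E_{r,N}$-module.*

*(a) $T$ has width at most $r$. If $\mathfrak eT=0$, it has width less than $r$.*

*(b) There is $K$ such that, for all $\omega\in B_r(K)$ and $m\in T$, the map $S\to T$, $f\mapsto(f\omega)m$, is a differential operator of order less than $K$.*

*(c) If $r=1$, then for each $s$ there is $K$ such that every $\Delta_{ab}^KV^{\otimes s}$ kills $T$.*

*Proof.* Consider $\pi:S\otimes V^{\otimes s}\to\operatorname{End}T$, $f\otimes\omega\mapsto f\mu(\omega)$. Let $J_j\subset S\otimes A^{\otimes s}$ be the incidence ideal in position $j$. We claim that
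$$\pi\big(J_j^{N+j-1}(S\otimes V^{\otimes s})\big)=0.\tag{3}$$
For $j=1$ this is the definition. For $j>1$, interchange positions $j-1$ and $j$. The commutator term loses at most one power of $J$, so induction applies to both terms.

By the Nullstellensatz, if an ideal $\mathfrak a$ vanishes on the set $\{(\xi,y):y_1,\dots,y_s\in\xi\}$, then $\pi$ kills $\mathfrak a^K(S\otimes V^{\otimes s})$ for some $K$. If $\mathfrak eT=0$, we may restrict to those $\xi$ with fewer than $r$ distinct points.

For (a), take $\mathfrak a=\mathfrak d_s(y)$ with $s=r+1$ or $s=r$. For (b), take $s=r$ and $\mathfrak a=\mathfrak d_r(y)\cdot(f(\xi)-f(y):f\in S)$. For (c), take $\mathfrak a=\Delta_{ab}$. ∎

### Splitting the action

An *$r$-fold module* is a vector space with $r$ mutually commuting structures of differentiable $AV$-module. It is an $R$-module with representations $\rho_1,\dots,\rho_r$ of $V$. The action $\rho=\sum\rho_i$ makes it a differentiable $A^{(r)}V$-module. An *$r$-fold sheaf* is a quasi-coherent sheaf on $X^r_\circ$ with such a structure extending its $R$-module structure.

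For an $\mathcal E_{r,N}$-module $T$, the sheaf $\mathcal T=\mathcal O\otimes_ST$ on $X^r_\circ$ is an $\mathfrak S_r$-equivariant $r$-fold sheaf. Indeed, over $X^r_\circ$ the incidence variety is a disjoint union of $r$ graphs. By the Chinese remainder theorem, the diagonal map $V\to V^{\oplus r}$ induces an isomorphism of Lie algebroids
$$(\mathcal O\otimes V)/J^N(\mathcal O\otimes V)\ \cong\ \bigoplus_{i=1}^r(\mathcal O\otimes V)/\Delta_{i,r+1}^N(\mathcal O\otimes V).$$
This defines the $\rho_i$. It also shows that every $\rho$-stable quasi-coherent subsheaf is stable under each $\rho_i$.

On a chart, Taylor expansion gives $\mathcal E_{1,N}\cong\mathcal D\otimes U(\mathfrak l)$ [BI]. So if $\theta\in S$ and $O=\{\theta\ne0\}\subset X^r_\circ$ lies in the $r$-th power of a chart, then
$$\mathcal O(O)\otimes_S\mathcal E_{r,N}\cong\mathcal D(O)\otimes U(\mathfrak l)^{\otimes r}.\tag{4}$$

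### Separating the points

The following device is used for tensor densities in [FKK]. Divide the positions of $V^{\otimes s}$ into $r$ consecutive nonempty blocks, of sizes $s_1,\dots,s_r$. Let $\mathfrak b$ be the product of the $\Delta_{ab}$ with $a,b$ in different blocks. For $\sigma\in\mathfrak S_r$ and $q_i\in V^{\otimes s_i}$, put
$$\rho_\sigma(q_1\otimes\dots\otimes q_r)=\prod_i\rho_{\sigma(i)}\mu(q_i).$$

Expand $\rho\mu(\omega)$ by assigning one $\rho_i$ to each position. Let $\omega\in\mathfrak b^KV^{\otimes s}$ with $K$ large. By Lemma 3.1(c), a term vanishes whenever two different blocks share an index. Therefore
$$\rho\mu(\omega)=\sum_{\sigma\in\mathfrak S_r}\rho_\sigma(\omega).\tag{5}$$
For the same reason, $\omega$ kills any given $j$-fold module with $j<r$, once $K$ is large.

Call an $A^{\otimes s}$-submodule $Q\subset V^{\otimes s}$ *linear* on an $AV$-module if, on that module,
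$$\mu(\Phi q)=\mu(q)\circ\Phi(x,\dots,x)\qquad(\Phi\in A^{\otimes s},\ q\in Q).$$

**Lemma 3.2.** *Let $Q_i\subset V^{\otimes s_i}$ be $A^{\otimes s_i}$-submodules, and let $Y$ be a finite direct sum of $r$-fold modules. Suppose that for each summand and each $\sigma$, either every $Q_i$ is linear for $\rho_{\sigma(i)}$, or some $Q_i$ acts by zero under $\rho_{\sigma(i)}$. Then there is $K$ such that, for $q\in\bigotimes Q_i$ and $\phi\in\mathfrak d^K$, the operator*
$$z(q,\phi)=\sum_\sigma\rho_\sigma(q)\circ\sigma(\phi)$$
*on $Y$ is induced by an element of $U$. For fixed $q,\phi$ and all $\psi\in A_l^{\otimes r}$, the operator $z(q,\phi\psi)$ is induced by an element of $U_{O(l)}$.*

*Proof.* Let $K_0$ be an exponent for which (5) holds. Identifying the points within each block maps $\mathfrak b^{K_0}$ onto an ideal containing some $\mathfrak d^K$. Lift $\phi$ to $\Phi\in\mathfrak b^{K_0}$. In either case of the hypothesis, $\rho_\sigma(\Phi q)=\rho_\sigma(q)\circ\sigma(\phi)$. So $\mu(\Phi q)$ induces $z(q,\phi)$. For the last assertion, lift $\psi$ using the first position of each block, and use $V_l\subset U_l$. ∎

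Write $\operatorname{Tr}=\sum_{\sigma\in\mathfrak S_r}\sigma$. If $Y$ is equivariant and $m\in Y$ is $\mathfrak S_r$-invariant, then
$$z(q,\phi)m=\operatorname{Tr}\big(\rho_{\rm id}(q)(\phi m)\big).\tag{6}$$

### Quadratic tensors

Put $\Delta=\Delta_{12}$ and $\delta f=1\otimes f-f\otimes1$. Let $\mathcal K^p=\Delta^p(A\otimes V)\subset A\#U$, and let $e_p(f,\eta)=(\delta f)^p(1\otimes\eta)\in\mathcal K^p$. For $p\ge1$, the space $\mathcal K^p$ is $V$-stable and commutes with $A$, and $[\mathcal K^p,\mathcal K^p]\subset\mathcal K^{2p-1}$. An $AV$-module has *order at most $p$* if $\mathcal K^{p+1}$ kills it. The modules of order zero are the $\mathcal D$-modules.

Put $Q(p)=\Delta^{2p}V^{\otimes2}$. By polarization, it is spanned by the tensors $(\delta f)^{2p}\eta\otimes\xi$. On a module of order at most $p$, such a tensor acts by
$$\begin{cases}2\big(\eta(f)\,e_1(f,\xi)-e_1(f,\eta)\,e_1(f,\xi)\big),&p=1,\\ (-1)^p\binom{2p}{p}\,e_p(f,\eta)\,e_p(f,\xi),&p\ge2.\end{cases}\tag{7}$$
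Compare [BR2, §5] and [PT].

For $p=1$, substitute $\rho(f\eta)=f\rho(\eta)+e_1(f,\eta)$ and $e_1(f^2,\eta)=2fe_1(f,\eta)$. For $p\ge2$, use the map $\pi$ of Lemma 3.1, with base point $x$, and expand $(a-b)^{2p}$, where $a=f(y_1)-f(x)$ and $b=f(y_2)-f(x)$. The term $b^{2p}$ vanishes by (3). For $j\ge1$, the term $a^jb^{2p-j}$ gives $e_j(f,\eta)e_{2p-j}(f,\xi)$, which vanishes unless $j=p$.

The operators (7) are $A$-linear and depend $A$-bilinearly on $\eta,\xi$. So $Q(p)$ is linear on modules of order at most $p$.

## 4. Polynomial growth forces finite width

The adjoint module has order one, with $e_1(f,\eta)\zeta=-\zeta(f)\eta$. By (7), $(\delta f)^2\xi\otimes\xi$ acts on it by $\zeta\mapsto-4\xi(f)\zeta(f)\xi$. These operators span every fibre of $\operatorname{End}_AV$, so $Q(1)$ maps onto $\operatorname{End}_AV$. Applying Lemma 3.2 and (6) to $V^{\otimes r}$, we obtain $K$ with the following property.

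**(∗)** For $h\in\mathfrak d^K\operatorname{End}_R(V^{\otimes r})$, the map $u\mapsto\operatorname{Tr}(hu)$ on symmetric tensors is induced by an element of $U$ which kills $V^{\otimes j}$ for all $j<r$. For fixed $h$ and all $\psi\in A_l^{\otimes r}$, the element for $\psi h$ can be taken in $U_{O(l)}$.

**Proposition 4.1.** *Every nonzero two-sided ideal $I\subset U$ contains some $\mu B_r(N)$.*

*Proof.* By the PBW theorem, $I$ contains an element $\mu(u_0)+\dots+\mu(u_r)$ with $u_j\in V^{\otimes j}$ symmetric and $u_r\ne0$. We may assume $r\ge1$. The ideal
$$\mathfrak c=\{\phi\in R:\ \mu\operatorname{Tr}(\phi V^{\otimes r})\subset I\}$$
is $V$-stable. By (∗), it contains $\mathfrak d^K\lambda(u_r)$ for every $R$-linear form $\lambda$ on $V^{\otimes r}$. So $\mathfrak c\ne0$.

At a point of $X^r_\circ$, any positive order of vanishing can be lowered by applying an element of $V$. Hence $\mathfrak c$ has no zeros on $X^r_\circ$, and $\mathfrak c\supset\mathfrak d^N$ for some $N\ge2$. Finally, $\mu\operatorname{Tr}=r!\,\mu$ on $B_r(N)$ by (P1). ∎

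**Proposition 4.2.** *Every nonzero $V$-module of finite GK dimension has a nonzero submodule of finite width.*

*Proof.* Choose $m\ne0$ and $g$ with $\dim U_lm=O(l^g)$. Fix $r>\max(6g,1)$. For $f\in A$ and $\eta\in V$ put
$$\theta=\prod_i\eta(f)(x_i)\prod_{i<j}\big(f(x_i)-f(x_j)\big)^2\in S\cap\mathfrak d^2.$$
Finitely many nonzero functions of this form have no common zero on $X^r_\circ$. Fix one of them, and let $l$ be large.

*Step 1: counting.* This step is modelled on Joseph's proof of Bernstein's inequality. Put $p_j=\sum_if(x_i)^j$. The symmetric tensors
$$u=P(p_1,\dots,p_r)\,\eta^{\otimes r},\qquad \deg P\le l,$$
form a space of dimension $\binom{l+r}r$, and $\mu(u)\in U_{O(l)}$. On the other hand, $\operatorname{Hom}(U_{l^3}m,U_{2l^3}m)$ has dimension $O(l^{6g})$. So some such $u\ne0$ kills $U_{l^3}m$. Then every tensor in $U_{l^3}\cdot u$, for the adjoint action, kills $m$.

*Step 2: differentiating.* Identify $S\eta^{\otimes r}$ with $S$. A field $a\eta$ acts on this space as the derivation $a\eta$ plus multiplication by an element of $S$. By (∗), multiplication by any element of $\theta^KS$ is induced by $U$. Hence so is every derivation in $\theta^KS\cdot(A\eta)$.

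The Vandermonde formula gives $\det\big((f^{i-1}\eta)(p_j)\big)_{i,j=1}^r=r!\,\theta$. So there are derivations $\partial_i\in\theta^{-1}S\cdot(A\eta)$ of $S[\theta^{-1}]$ with $\partial_ip_j=\delta_{ij}$. Put $b=K+2$. The operators
$$\theta^{b(k+1)}\circ\partial_i\circ\theta^{-bk}=\theta^b\partial_i-bk\,\theta^{b-1}\partial_i(\theta)\qquad(k\ge0)$$
are all induced by elements of one fixed $U_C$.

Let $e=\deg P$. Some partial derivative of $P$ of order $e$ is a nonzero constant. Composing $e$ of these operators therefore gives $\theta^{be}\eta^{\otimes r}\in U_{Cl}\cdot u$.

*Step 3: filling out.* For $\omega\in V_{2l^2}^{\otimes r}$, apply (∗) to $\theta^{be}\eta^{\otimes r}$ with
$$h=\theta^{K+b(l-e)}\prod_{i<j}\big(f(x_i)-f(x_j)\big)^2\ \omega\otimes(df)^{\otimes r}.$$
This $h$ is a combination of finitely many fixed elements of $\mathfrak d^K\operatorname{End}_R(V^{\otimes r})$, with coefficients of degree $O(l^2)$. Putting $k=bl+K+1$, we get $\operatorname{Tr}(\theta^k\omega)\in U_{O(l^2)}\cdot u$. By Step 1 and (P1), $\theta^kV_{2l^2}^{\otimes r}$ kills $m$.

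This holds for each of our functions $\theta_1,\dots,\theta_w$. By the Nullstellensatz, $G_r^a\subset\sum_i\theta_iR$ for some $a\ge1$. Hence $G_r^{awk}\subset\sum_i\theta_i^kA_{O(l)}^{\otimes r}$. For large $l$ it follows that
$$B_r(awk,\,l^2)\,m=0\qquad\text{and}\qquad l^2\ge C_r\,awk.$$
By Proposition 2.2, either $B_r(awk)$ kills $m$, or some $B_{r-1}(N')$ kills a nonzero vector. In both cases (P2) gives the required submodule. ∎

## 5. The dimension bound and Theorem C

**Proposition 5.1.** *Let $M=Um$ have width $r\ge1$.*

*(a) There is a $V$-homomorphism from $M$ to a differentiable $A^{(r)}V$-module whose image has width $r$.*

*(b) $\operatorname{GKdim}M\ge rn$.*

*Proof.* (a) Suppose $B_{r+1}(N)M=0$. The module $\mathcal E_{r,rN}\otimes_UM$ is the quotient of $S\otimes M$ by the span of the elements $\sum f_j\otimes v_jm'$ with $\sum f_j\otimes v_j\in J^{rN}(S\otimes V)$.

For $\omega\in B_r(N)$, the map $f\otimes m'\mapsto(f\omega)m'$ kills this span, because $\mathfrak d_r^NJ^{rN}\subset\mathfrak d_{r+1}^N$. So $B_r(N)$ kills the kernel of $M\to\mathcal E_{r,rN}\otimes_UM$. By Lemma 2.1, the image has width $r$.

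(b) Replace $M$ by this image, and take $K$ as in Lemma 3.1(b). Make $\operatorname{Hom}(S,M)$ an $A^{(r)}V$-module by
$$(f'\varphi)(f)=\varphi(f'f),\qquad (v\varphi)(f)=v\varphi(f)-\varphi(v(f)).$$
Let $\widehat M$ be the image of the homomorphism
$$B_r(K)\otimes M\to\operatorname{Hom}(S,M),\qquad\omega\otimes m'\mapsto\big(f\mapsto(f\omega)m'\big).$$
For $r=1$ this is the cover of [BF].

By Lemma 3.1(b), each element of $\widehat M$ is determined by its restriction to $S_K$. So for $y\in\widehat M$, the space $S_lU_ly$ embeds in $\operatorname{Hom}(S_K,U_{O(l)}m)$. Thus $\operatorname{GKdim}\widehat M\le\operatorname{GKdim}M$.

The $S$-module $B_r(K)$ is finitely generated, and no $B_r(N')$ kills $m$. Hence $\widehat M$ is not $\mathfrak e$-torsion. Choose $y\in\widehat M$ whose annihilator in $S$ is a prime $\mathfrak p\not\supset\mathfrak e$, of height $b$ say.

Since $V$ spans the tangent spaces of $X^r_\circ$, there are $f_1,\dots,f_b\in\mathfrak p$ and $v_1,\dots,v_b\in V$ with $\det(v_i(f_j))\notin\mathfrak p$. Replacing the $f_j$ by $S$-linear combinations, we may assume $v_i(f_j)=\delta_{ij}\theta$ with $\theta\notin\mathfrak p$. For multi-indices with $|\beta|\le|\alpha|$, the Leibniz rule gives
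$$f^\alpha v^\beta y=\delta_{\alpha\beta}\,\alpha!\,(-\theta)^{|\alpha|}y.$$
Let $g$ run over the monomials in $rn-b$ elements of $S$ that are algebraically independent modulo $\mathfrak p$. The displayed formula shows that the vectors $gv^\alpha y$ are linearly independent. Hence $\operatorname{GKdim}\widehat M\ge rn$. ∎

**Proof of Theorem C.** First let $M$ be any $V$-module of GK dimension less than $2n$. Let $M_1$ be the submodule of vectors killed by some $B_2(N)$. We claim that $M_1=M$.

Otherwise, Propositions 4.2 and 5.1, applied to $M/M_1$, give $m\notin M_1$ and $N\ge2$ with $B_2(N)m\subset M_1$. The finite-dimensional space $B_2(N,C_2N)m$ lies in a submodule $M'$ of width at most $1$. Let $M''$ be the preimage of $(M/M')^V$.

As $V$ is perfect, $M/M''$ has no nonzero invariants. So Proposition 2.2 gives $B_2(N)m\subset M''$. By Lemma 2.1, $M''$ has width at most $1$, and then so does $Um$. This contradiction proves the claim.

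Now let $M$ be an $AV$-module of GK dimension less than $2n$, and let $m\in M$. Choose $N\ge2$ such that $B_2(N)$ kills $m,t_1m,\dots,t_\nu m$. For a symmetric tensor $\omega=\sum\eta\otimes\xi\in B_2(N)$ we have $\sum\eta(\xi(t_a))=0$, since $N\ge2$. Therefore
$$0=[\mu(\omega),t_a]\,m=2\sum\eta(t_a)\,\xi m.$$
So the elements $(dt_a\otimes1)\omega\in A\otimes V$ kill $m$.

Their span over $A\otimes1$ is stable under $A^{(2)}$, and these two algebras generate $A\otimes A$. The span is thus an $A\otimes A$-submodule. It equals $A\otimes V$ away from the diagonal, so it contains some $\mathcal K^{N'}$. The vectors killed by $\mathcal K^{N'}$ form a submodule. Hence a finitely generated $M$ is differentiable.

For sharpness take $A\otimes A$, with $A$ acting on the first factor and $V$ acting diagonally. It has GK dimension $2n$. It is generated by $1\otimes t$ for any nonconstant $t$, since $Ut=A$. No $\mathcal K^N$ kills it. ∎

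**Remark 5.2.** Let $\mathcal M$ be a holonomic module over the completed sheaf $\widehat{\mathcal{AV}}$ of [BI, BR2]. The proof shows that each section over a chart is killed by some $\mathcal K^N$. Suppose the annihilator of each section in the Lie algebra of formal jets is closed. This holds if the action is continuous for some Hausdorff topology on the sections, for instance if $\bigcap_l\mathcal I_l\mathcal M=0$ in the notation of [BR2]. Then the closure of one $\mathcal K^N$ kills a finite generating set. This closure is a Lie ideal commuting with $A$, so $\mathcal M$ is differentiable.

## 6. Proof of Theorem A

Simple modules of width $0$ are trivial, so assume $r\ge1$. Let $T$ be a simple differentiable $A^{(r)}V$-module with $\mathfrak eT\ne0$. The vectors killed by $\mathfrak e$ form a submodule, so $T$ has no $\mathfrak e$-torsion. Hence $T$ embeds in $\Gamma(\mathcal T)^{\mathfrak S_r}$.

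By descent, an equivariant $r$-fold subsheaf of $\mathcal T$ is generated by its intersection with $T$. So it is $0$ or $\mathcal T$. The sheaf $\mathcal T$ is generated by one section, so it has a maximal proper $r$-fold subsheaf. The translates of this subsheaf intersect in $0$. Thus $\mathcal T$ is a finite direct sum of simple $r$-fold sheaves, all conjugate under $\mathfrak S_r$.

Call an index $i$ *flat* for a simple $r$-fold sheaf $\mathcal F$ if $\rho_i$ has order zero. The sections killed by $\mathcal K^1$ under $\rho_i$ form an $r$-fold subsheaf. So $T$ is admissible exactly when the summands of $\mathcal T$ have no flat index.

### Levels

Suppose $\rho_i$ has order exactly $p\ge1$ on the simple sheaf $\mathcal F$. If $Q(p)$ acts nontrivially under $\rho_i$, we say that $i$ has *level* $p$.

Suppose instead that $Q(p)$ acts by zero. If $p\ge2$, the operators $e_p(f,\eta)$ commute, and they have square zero by (7). Finitely many of them generate the image of $\mathcal K^p$ over $A$. Their common kernel is therefore a nonzero $r$-fold subsheaf. So $\mathcal K^p$ kills $\mathcal F$, a contradiction.

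Hence $p=1$, and in a chart (7) reads $E_{ab}E_{ac}=\delta_{ab}E_{ac}$. In particular $E_{aa}^2=E_{aa}$, and $E_{ab}^2=0$ for $a\ne b$. The quotient of $U(\mathfrak{gl}_n)$ by these relations is finite-dimensional, and its modules have weights in $\{0,1\}^n$. So they are direct sums of the modules $\Lambda^k\Bbbk^n$. By simplicity only one $k$ occurs, and $k\ge1$. Thus
$$\mathcal F=\mathcal P\otimes\operatorname{pr}_i^*\Omega^k,\qquad\mathcal P=\mathcal Hom_{\mathcal O,\,\mathfrak{gl}_n}(\operatorname{pr}_i^*\Omega^k,\mathcal F),$$
where $\rho_i$ has order zero on $\mathcal P$. In this case we say that $i$ has *level* $-k$.

**Lemma 6.1.** *For each level $\tau$ there are $s\ge1$ and an $A^{\otimes s}$-submodule $Q(\tau)\subset V^{\otimes s}$ with these properties. At an index of level less than $\tau$, it acts by zero. At an index of level $\tau$, it is linear and its elements have zero common kernel.*

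*Proof.* For $\tau>0$ use $Q(\tau)$ from §3 and formula (7). The common kernel is a proper $r$-fold subsheaf, hence zero.

Let $\tau=-k$. On $\mathcal P\otimes\operatorname{pr}_i^*\Omega^\bullet$, let $d$ be the de Rham differential in the $i$-th variable. Then $\rho_i(\eta)=d\iota_\eta+\iota_\eta d$ and $e_1(f,\eta)=df\wedge\iota_\eta$. Since $d$ commutes with $\rho_i$, the tensor $\eta_1\otimes\dots\otimes\eta_s$ acts by $dH+Hd$, where $H=\iota_{\eta_1}\rho_i(\eta_2)\cdots\rho_i(\eta_s)$. By induction on $s$, the tensor
$$\prod_{j=2}^s\big(f_j(y_j)-f_j(y_{j-1})\big)\ \eta_1\otimes\dots\otimes\eta_s$$
acts by $dh+hd$, where $h=\iota_{\eta_1}e_1(f_2,\eta_2)\cdots e_1(f_s,\eta_s)$. Multiplying the tensor by $\Phi\in A^{\otimes s}$ multiplies $h$ by $\Phi(x,\dots,x)$.

Write $\mathrm{id}_V=\sum_adt_a\otimes\zeta_a$ with $\zeta_a\in V$. On $j$-forms, $\epsilon=\sum_ae_1(t_a,\zeta_a)$ acts by $j$, and $\gamma=\sum_{a,b}e_1(t_a,\zeta_b)e_1(t_b,\zeta_a)$ acts by $j(n+1-j)$. So the homogeneous expression
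$$\prod_{l=k+1}^n\big(l\gamma-(n+1-l)\epsilon^2\big)$$
acts by $\prod_l(n+1)j(l-j)$. This is nonzero for $j=k$ and zero for $k<j\le n$.

With $s=2(n-k)+1$, we obtain tensors $q_\eta$ for which $h=\iota_\eta$ in degree $k$ and $h=0$ in higher degrees. Let $Q(-k)$ be the $A^{\otimes s}$-module they generate. Then $\Phi q_\eta$ acts by $d\iota_\eta\circ\Phi(x,\dots,x)$ in degree $k$, and by zero in higher degrees.

Finally, suppose $d\iota_\eta m=0$ for all $\eta$. Replacing $\eta$ by $f\eta$ gives $df\wedge\iota_\eta m=0$. Hence $km=\epsilon m=0$. ∎

**Lemma 6.2.** *Let $\mathcal G$ be an equivariant quasi-coherent sheaf on $X^r_\circ$, and let $P:Y\to\Gamma(\mathcal G)$ be a differential operator of $R$-modules. If $\operatorname{Tr}P(\mathfrak d^KY)=0$, then $P=0$.*

*Proof.* Use induction on the order. For $f\in S$, the operator $[P,f]$ satisfies the same hypothesis, so it vanishes. As $X^r_\circ$ is étale over $X^{(r)}$, it follows that $P$ is $R$-linear. Thus $\sum_\sigma\sigma(\phi)\,\sigma(Py)=0$ for all $\phi\in\mathfrak d^K$.

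Near any point of $X^r_\circ$ we can choose $r!$ functions $\phi_j\in\mathfrak d^K$ for which the matrix $(\sigma(\phi_j))$ is invertible. Hence $Py=0$. ∎

For admissible $T$, let $|T|$ be the sum of the $r$ levels of a simple summand of $\mathcal T$.

**Proposition 6.3.** *Let $T,T'$ be admissible $A^{(r)}V$-modules with $|T'|\le|T|$. There is a subspace $Z\subset U$ with zero common kernel on $T$ such that, as operators on $T\oplus T'$,*
$$ZS\subset Z,\qquad zS_l\subset U_{O(l)}\ \text{ for each } z\in Z.$$

*Proof.* Let $\tau_1,\dots,\tau_r$ be the levels of a simple summand $\mathcal F$ of $\mathcal T$, and put $Q_i=Q(\tau_i)$. The levels $\tau'_i$ of any simple summand of $\mathcal T\oplus\mathcal T'$ satisfy $\sum\tau'_i\le\sum\tau_i$. So for each $\sigma$, either $\tau'_{\sigma(i)}=\tau_i$ for all $i$, or $\tau'_{\sigma(i)}<\tau_i$ for some $i$.

By Lemma 6.1, Lemma 3.2 applies to $\Gamma(\mathcal T\oplus\mathcal T')$. Let $Z$ be spanned by elements inducing the operators $z(q,\phi)$. Since $z(q,\phi)\circ f=z(q,\phi f)$ for $f\in S$, both inclusions hold.

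Suppose $m\in T$ and $Zm=0$. By (6) and Lemma 6.2, $\rho_{\rm id}(q)m=0$ for all $q$. Applying Lemma 6.1 one index at a time, we see that the component of $m$ in $\mathcal F$ is zero. Every nonzero element of $T$ generates $\mathcal T$, so $m=0$. ∎

### The module $L(T)$

Let $T$ be admissible, and take $T'=T$. If $M\subset T$ is a nonzero $V$-submodule, then $SM=T$. So $0\ne ZT=ZSM\subset M$. Hence
$$L(T)=UZT$$
is the unique simple $V$-submodule. If all levels are positive, then $Z$ acts $S$-linearly, and so $L(T)=T$.

**Width.** By Lemma 3.1, $L(T)$ has width at most $r$. Suppose $B_r(K)m=0$ for some $m\in T$ and some large $K$. Formula (5), with blocks of size one, and Lemma 6.2 give $\rho_1(v_1)\cdots\rho_r(v_r)m=0$ for all $v_i\in V$. By admissibility no $\rho_i(V)$ has nonzero invariants, so $m=0$. Thus $L(T)$ has width exactly $r$. By Proposition 5.1, its GK dimension is at least $rn$.

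**Dimension.** As $\mathcal E$ is Noetherian, finitely many $z_1,\dots,z_b\in Z$ generate the left ideal $\mathcal EZ$. The map $y\mapsto(z_jy)_j$ is then injective on $T$. For $0\ne m\in L(T)$, it sends $S_lU_lm$ into $(U_{O(l)}m)^{\oplus b}$. So $\operatorname{GKdim}T\le\operatorname{GKdim}L(T)$. The reverse inequality is clear, and $\operatorname{GKdim}T$ is an integer by §3.

**Uniqueness.** Suppose $L(T)\cong L(T')$. The widths agree, and we may assume $|T'|\le|T|$. Let $M\subset T\oplus T'$ be the graph of an isomorphism. If $T\not\cong T'$, then $SM=T\oplus T'$. Hence $ZT\oplus0\subset M$, which is impossible for a graph. So $T\cong T'$.

### Exhaustion

We have shown that condition 3 of Theorem A implies conditions 1 and 2. Conversely, let $M$ be simple and satisfy 1 or 2. By Proposition 4.2 or 4.1, $M$ has finite width $r$, and we may assume $r\ge1$.

By Proposition 5.1(a), $M$ embeds in a differentiable $A^{(r)}V$-module. Let $T$ be a simple quotient of the cyclic module $SM$. Then $M$ embeds in $T$, and $\mathfrak eT\ne0$ by Lemma 3.1(a). It remains to remove the flat indices.

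Write $\mathcal T=\bigoplus_I\mathcal T_I$, where $\mathcal T_I$ is the sum of the simple summands whose set of flat indices is $I$. Define
$$\nabla:\mathcal T\to\mathcal T^+=\bigoplus_I\Big(\mathcal T_I\otimes\bigotimes_{i\in I}\operatorname{pr}_i^*\Omega^1\Big)$$
by $(\nabla m)\big((v_i)_{i\in I}\big)=\prod_{i\in I}\rho_i(v_i)\,m$ on $\mathcal T_I$. This map commutes with $V$ and $\mathfrak S_r$.

If $\nabla m=0$, then $B_r(K)m=0$ for large $K$, by (5). Since $M$ is simple of width $r$, the map $\nabla$ embeds $M$ in $\Gamma(\mathcal T^+)^{\mathfrak S_r}$.

Tensoring with $\operatorname{pr}_i^*\Omega^1$ at a flat index preserves simplicity and gives that index level $-1$. It does not change the other orders. So $\mathcal T^+$ is a finite sum of simple sheaves without flat indices.

Now repeat the construction of $T$ using this new embedding of $M$. The sheaf of the resulting simple module $T_1\supset M$ is a subquotient of $\mathcal T^+$. Hence $T_1$ is admissible and $M\cong L(T_1)$. ∎

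## 7. Proofs of Theorems B and D

**Proof of Theorem B.** Suppose $Vm\ne0$. The module $M'=UVm=UFm$ is finitely generated, and $VM'=M'$ because $V$ is perfect. So $M'$ has a nontrivial simple quotient. By Theorem A, this quotient has GK dimension at least $n$.

By Theorem A again, the simple modules of GK dimension $n$ are the $L(T)$ with $r=1$ and $T$ holonomic. Choose a chart on which $T$ is nonzero. There $T$ remains simple and holonomic. By [BR2, Proposition 3.8 and Corollary 3.10], a simple differentiable holonomic module on a chart is the tensor product of a simple holonomic $\mathcal D$-module and a finite-dimensional simple $\mathfrak{gl}_n$-module $W$.

Write $W=W_0\otimes\Bbbk_\lambda$ with $W_0$ rational. Let $P\subset\operatorname{Hom}_A(\mathcal J^{W_0},T)$ be the submodule on which $\mathcal K^1$ acts by $\lambda\operatorname{tr}$. It is a $\mathcal D^\lambda$-module. On every chart, the evaluation map $P\otimes_A\mathcal J^{W_0}\to T$ is the inclusion of the $W$-isotypic part of the $\mathfrak l$-socle. So it is injective and nonzero, hence bijective. It follows that $P$ is simple and holonomic.

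Conversely, every submodule of $P\otimes_A\mathcal J^{W_0}$ has the form $P'\otimes_A\mathcal J^{W_0}$. So every simple holonomic $P$ gives a simple holonomic $T$. There are three cases.

* If $W$ is trivial, $T$ is not admissible.
* If $W$ is not an exterior power, the level is $1$ and $L(T)=T$.
* Otherwise $T=P\otimes_A\Omega^k$ with $P$ a $\mathcal D$-module and $k\ge1$. Then $ZT=\sum_\eta d\iota_\eta T=d(P\otimes_A\Omega^{k-1})$. This is a $V$-submodule, so it equals $L(T)$. ∎

**Proof of Theorem D.** By Theorem A, the nonzero primitive ideals are the ideals $\operatorname{Ann}_UL(T)$. Such an ideal determines the width $r$. The case $r=0$ gives the augmentation ideal and the empty multiset, so let $r\ge1$.

*Step 1: $\operatorname{Ann}_UL(T)=\operatorname{Ann}_UL(T')$ if and only if $\operatorname{Ann}_{\mathcal E}T=\operatorname{Ann}_{\mathcal E}T'$.* Assume $|T'|\le|T|$ and take $Z$ from Proposition 6.3. Since $ZL(T)\ne0$, either equality forces $ZT'\ne0$. Then $L(T')=UZT'$, as in §6.

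For $Y=T$ and for $Y=T'$, an element $u\in U$ kills $L(Y)$ exactly when $uUZ$ kills $Y$. An element $e\in\mathcal E$ kills $Y$ exactly when $Z\mathcal EeS$ kills $L(Y)$. The space $Z\mathcal EeS\subset Z\mathcal E$ acts on $T\oplus T'$ through $ZU\subset U$. Both implications follow.

*Step 2: localization.* Choose $O$ as in (4), meeting the supports of the one or two modules under consideration. Then $T$ embeds in $\mathcal T(O)$.

If $e\in\mathcal E$ kills $T$, it kills $\mathcal T(O)$. Indeed, for $m\in T$ the differential operator $\phi\mapsto e(\phi m)$ vanishes on $S$, so it vanishes on $\mathcal O(O)$ by étaleness. Conversely, by descent, the annihilator of $\mathcal T(O)$ in the algebra (4) is generated by elements of $\mathcal E$. So this annihilator and $\operatorname{Ann}_{\mathcal E}T$ determine each other.

The module $\mathcal T(O)$ is a sum of $\mathfrak S_r$-translates of a simple module $Y$ over $\mathcal D(O)\otimes U(\mathfrak l)^{\otimes r}$. Let $\mathfrak p_i$ be the annihilator of $Y$ in the $i$-th copy of $U(\mathfrak l)$. Every nonzero ideal of $U(\mathfrak l)/\mathfrak p_i$ maps $Y$ onto $Y$, so $\mathfrak p_i$ is prime. The centre of the Goldie quotient ring embeds in the endomorphism ring of $Y$, which is $\Bbbk$; compare [Di, 4.1.6]. So $\mathfrak p_i$ is rational.

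We use two standard facts. Rational primes in the enveloping algebra of a finite-dimensional Lie algebra are primitive [Mo, IS]. A nonzero ideal in a tensor product of rational prime algebras contains a nonzero pure tensor [Lo, §1]. As $\mathcal D(O)$ is central simple, the second fact shows that $\operatorname{Ann}Y$ is generated by $\mathfrak p_1,\dots,\mathfrak p_r$. By the first fact and admissibility, $\mathfrak p_i\in\Pi$.

The annihilator of $\mathcal T(O)$ is the intersection of the translates of $\operatorname{Ann}Y$, and these translates are its minimal primes. So it determines the multiset $\{\mathfrak p_i\}$ and is determined by it.

*Step 3: realization.* Take distinct points $p_i$ and nontrivial simple $\mathfrak l$-modules $W_i$. Put $T_i=R_{p_i}(W_i)$ and $T=\bigotimes_iT_i$. This is a simple $r$-fold module supported at the point $p=(p_i)$ of $X^r_\circ$. On any given vector, each element of $R$ acts as some element of $S$, and each $\rho_i(v)$ acts as some $\rho(v')$. So $T$ is admissible, with multiset $\{\operatorname{Ann}W_i\}$.

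This multiset does not depend on the coordinates. Coordinate changes act on $\mathfrak l$ through a connected group with Lie algebra $\mathfrak l$, so they preserve all ideals of $U(\mathfrak l)$. Since $p$ can be chosen in any $O$, Steps 1 and 2 give the asserted bijection.

Finally, let $\tau_i$ be the level of $T_i$. In $z(q,\phi)$ we may choose $\phi$ equal to $1$ to high order at $p$, and equal to $0$ to high order at its other translates. This gives $ZT=\bigotimes_i\mu(Q(\tau_i))T_i$. Each factor is a $V$-submodule and hence equals $L(T_i)$. Therefore $L(T)=\bigotimes_iL(T_i)$. ∎
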